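\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{ques}{Question}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{notation}{Notation}[section]
\newtheorem{remark}{Remark}[section]

\newcommand{\Z}{\mathbb Z}
\newcommand{\m}{\mathfrak m}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}

\begin{document}

\title{The exact order of growth in Zelmanov's problem on nil rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F_{l,n}$ be the free $l$-generated associative ring with the identity $x^n=0$, and let $N(l,n)$ be its nilpotency degree. E.~I.~Zelmanov asked in 1993 how fast $N(2,n)$ grows. We determine the order of $N(l,n)$ in both variables: for all $l,n\geqslant 2$,
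$$\frac{(l-1)(n-1)^3}{64}<N(l,n)<460\,l\,n^3 .$$
The order is the same for algebras over any field of fixed characteristic $p$, finite or infinite, when $n\geqslant p$. The main new step is a theorem on extension of scalars: if a ring $A$ satisfies $x^n=0$, then $A\otimes_{\Z}\Phi$ satisfies $x^{6n-5}=0$ for every commutative ring $\Phi$. Its proof combines Weierstrass division in a nilpotent ring with interpolation of polynomials. This theorem reduces the problem to invariants of matrices, which we estimate using the Brian\c con--Skoda theorem and a recent linear bound for the length of matrix algebras.
\end{abstract}

\medskip
{\bf Keywords:} nil rings, nilpotency degree, Burnside-type problems, Shirshov theorem on height, matrix invariants.

\section{Introduction}

\subsection{Zelmanov's question}

Rings are associative and need not have a unit, except for commutative rings of coefficients, which are unital. The \emph{nilpotency degree} of a ring $A$ is the least $c$ such that $A^c=0$. By Levitzki's theorem \cite{Lev}, a finitely generated ring with the identity $x^n=0$ is nilpotent.

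\begin{notation}
$N(l,n)$ is the nilpotency degree of the free $l$-generated ring $F_{l,n}$ with the identity $x^n=0$. For a field $K$, the number $N_K(l,n)$ is defined in the same way for $K$-algebras.
\end{notation}

The generators of any $l$-generated algebra with this identity generate a subring which is a quotient of $F_{l,n}$. Hence $N(l,n)$ bounds the nilpotency degree over every ring of coefficients, and in particular $N_K(l,n)\leqslant N(l,n)$. The following problem appears in the Dniester Notebook \cite{Dn}.

\begin{ques}[E.~I.~Zelmanov, 1993]
Does $N(2,n)$ grow exponentially with $n$?
\end{ques}

\subsection{Known estimates from above}

One approach is combinatorial and goes through Shirshov's theorem on height \cite{Sh}. It works over any coefficients. It gave exponential estimates in the papers of Belov \cite{Bel} and Klein \cite{Kl85,Kl00}. Belov and Kharitonov \cite{BK} then answered Zelmanov's question in the negative by proving $N(l,n)\leqslant l\,n^{O(\log n)}$. They also raised the problem of polynomial estimates.

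The other approach goes through invariants of matrices. In characteristic zero, Razmyslov \cite{Raz} proved $N_K(l,n)\leqslant n^2$. For an \emph{infinite} field of positive characteristic, Domokos \cite{Dom} proved
$$N_K(l,n)\leqslant (l+2)n^4,$$
using results of Zubkov \cite{Zub} and of Derksen and Makam \cite{DM}. His paper is the closest predecessor of the present one, and we use his reduction.

The second approach needs enough scalars to split the identity into homogeneous components. Over $\Z$ or a small finite field they are not available. For example, substituting $x=a+b$ gives only the \emph{sum} of the homogeneous components of $(a+b)^n$. So this approach did not apply to the ring in Zelmanov's question.

\subsection{The results obtained}

{\bf The main result} is the following.

\begin{theorem}\label{t:main}
For all $l,n\geqslant 2$,
$$\frac{(l-1)(n-1)^3}{64}<N(l,n)<460\,l\,n^3 .$$
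In particular, $N(2,n)$ has order $n^3$.
\end{theorem}

The lack of scalars is overcome by the next theorem. It does not involve the number of generators.

\begin{theorem}\label{t:scal}
If a ring $A$ satisfies $x^n=0$, then for every commutative ring $\Phi$ the ring $A\otimes_{\Z}\Phi$ satisfies $x^{6n-5}=0$. In particular, this holds for the polynomial rings over $A$ in any number of commuting variables.
\end{theorem}

\begin{corollary}\label{c:mat}
If a ring $A$ satisfies $x^n=0$, then the matrix ring $M_k(A)$ satisfies $x^{6kn}=0$.
\end{corollary}

For earlier work on indices of nility see \cite{Kl00}.

Let $\beta_K(n,l)$ be the least $b$ such that the algebra of invariants of $l$ matrices of size $n$ under simultaneous conjugation is generated in degrees at most $b$. The estimate in \cite{DM} is $\beta_K(n,l)\leqslant (l+1)n^4$.

\begin{theorem}\label{t:inv}
If $K$ is algebraically closed of positive characteristic and $l\geqslant2$, then
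$$\beta_K(n,l)<\frac{3}{\sqrt2}\,n\,\bigl((l-1)n^2+1\bigr).$$
\end{theorem}

\subsection{On estimates from below}

Kuzmin \cite{Kuz} proved $N_K(2,n)\geqslant n(n+1)/2$ in characteristic zero; see \cite{Dom} for arbitrary characteristic. In characteristic $p\leqslant n$ the degree is unbounded as a function of $l$ \cite{DKZ}. We obtain a cubic estimate.

\begin{theorem}\label{t:low}
Let $K$ be any field of characteristic $p$, where $0<p\leqslant n$, and let $l\geqslant 2$. Then
$$N_K(l,n)>(l-1)(p-1)\left\lfloor\frac{n+p}{2p}\right\rfloor^3 .$$
\end{theorem}

The integer part here is at least $n/(3p)$. So Theorems \ref{t:main} and \ref{t:low} show that $N_K(l,n)$ has order $ln^3$ for fixed $p$ and $n\geqslant p$.

We prove Theorems \ref{t:scal}, \ref{t:inv} and \ref{t:low} in three independent sections, and then deduce Theorem \ref{t:main}.

\section{Extension of scalars in nil rings}

\subsection{The outline of the proof of Theorem \ref{t:scal}}

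The identity $x^n=0$ says that the resolvent $(\lambda-x)^{-1}$ has a pole of order at most $n$ at $\lambda=0$. Lemma \ref{l:res} shows that this remains true when $x$ depends polynomially on $\lambda$. Polynomials in $\lambda$ can therefore serve as scalars, and there are infinitely many of them. Interpolating at such scalars costs some powers of $\lambda$, which are counted in Lemma \ref{l:int}.

If the coefficient ring has three elements with invertible differences, the cost is small enough. The ring $\Z$ has only two. We therefore first treat linear combinations of two elements (Lemma \ref{l:two}), using all three points of the projective line over $\mathbb F_2$. This allows us to adjoin a sixth root of unity, which serves as the third element.

\subsection{Poles of resolvents}

\begin{notation}
For elements $z_1,\dots,z_r$ of a ring and $\alpha\in\Z_{\geqslant0}^r$, let $Z_\alpha=Z_\alpha(z_1,\dots,z_r)$ be the sum of all words containing $z_i$ exactly $\alpha_i$ times for each $i$. Put $Z_0=1$ and $|\alpha|=\sum\alpha_i$. For commuting variables $c_i$ we have
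\begin{equation}\label{e:pow}
(c_1z_1+\dots+c_rz_r)^j=\sum_{|\alpha|=j}Z_\alpha c^\alpha .
\end{equation}
\end{notation}

In this subsection $A$ is a nilpotent algebra over a commutative ring $\Phi$, and $A$ satisfies $x^n=0$. Put $A^\sharp=\Phi\oplus A$, and let $\lambda$ be a central variable.

\begin{lemma}[basic]\label{l:res}
For every $P(\lambda)\in A[\lambda]$ we have
$$(\lambda-P(\lambda))^{-1}\in\lambda^{-n}A^\sharp[\lambda].$$
\end{lemma}

\begin{proof}
The argument is Weierstrass division. Write $P=\sum_i p_i\lambda^i$. Put $u_0=0$ and $u_{j+1}=\sum_i p_iu_j^{\,i}$. By induction $u_{j+1}-u_j\in A^{j+1}$. So the sequence stabilizes at an element $z\in A$ with $z=\sum_i p_iz^i$. Then
$$P(\lambda)-z=\sum_i p_i(\lambda^i-z^i)=Q(\lambda)(\lambda-z),$$
where $Q=\sum_{i\geqslant1}p_i(\lambda^{i-1}+\lambda^{i-2}z+\dots+z^{i-1})\in A[\lambda]$. Hence
$$\lambda-P(\lambda)=(1-Q(\lambda))(\lambda-z).$$
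The element $Q$ is nilpotent, so $(1-Q)^{-1}\in A^\sharp[\lambda]$. Since $z^n=0$, we have $(\lambda-z)^{-1}=\sum_{j<n}z^j\lambda^{-j-1}$.
\end{proof}

\begin{notation}\label{n:G}
Fix $z_1,\dots,z_r\in A$. Let $D$ be the largest value of $|\alpha|$ for which $Z_\alpha\ne0$. Put
$$G(c)=\sum_{|\alpha|\leqslant D}Z_\alpha\,c^\alpha\lambda^{D-|\alpha|},\qquad e=D-n+1 .$$
\end{notation}

\begin{corollary}\label{c:G}
For all $c\in\Phi[\lambda]^r$ we have $G(c)\in\lambda^{e}A^\sharp[\lambda]$.
\end{corollary}

\begin{proof}
By \eqref{e:pow}, $G(c)=\lambda^{D+1}\bigl(\lambda-\sum_i c_iz_i\bigr)^{-1}$. Apply Lemma \ref{l:res}.
\end{proof}

\subsection{Interpolation}

The nodes in the following proof are the usual ones in the theory of integer-valued polynomials; see \cite{CC}.

\begin{lemma}\label{l:int}
Suppose that $\Phi$ contains $q\geqslant2$ elements $s_0,\dots,s_{q-1}$ with invertible pairwise differences. Let $M$ be a $\Phi$-module. Let $g(c)=\sum_\beta g_\beta c^\beta$ be a polynomial in $c_1,\dots,c_r$ with coefficients $g_\beta\in M[\lambda]$. Suppose that $g(c)\in\lambda^eM[\lambda]$ for all $c\in\Phi[\lambda]^r$. Then $g_\alpha\in\lambda M[\lambda]$ in each of the following cases:

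a) $g$ has total degree at most $|\alpha|$ in $c$, and $|\alpha|/(q-1)<e$;

b) $|\alpha|+|\alpha|/(q-1)<e$.
\end{lemma}

\begin{proof}
For an integer $j=\sum_t j_tq^t$ written in base $q$, put $b_j=\sum_t s_{j_t}\lambda^t$. We may assume $s_0=0$, so that $b_j\in\Phi[\lambda]$. If $q^v$ is the exact power of $q$ dividing $j-i\neq0$, then $b_j-b_i$ is $\lambda^v$ times a unit of $\Phi[[\lambda]]$.

Let $0\leqslant j\leqslant a$. At most $\lfloor a/q^t\rfloor$ integers $i\ne j$ in $[0,a]$ are congruent to $j$ modulo $q^t$. Hence $\prod_{0\leqslant i\leqslant a,\ i\ne j}(b_j-b_i)$ is a unit times $\lambda^v$, where
$$v\leqslant\sum_{t\geqslant1}\lfloor a/q^t\rfloor\leqslant a/(q-1).$$

Use the nodes $\xi_j=b_j$ in case a), and the nodes $\xi_j=\lambda b_j$ in case b). The divided difference of order $a$ is the operation
$$f\longmapsto\sum_{j=0}^{a}f(\xi_j)\prod_{0\leqslant i\leqslant a,\ i\ne j}(\xi_j-\xi_i)^{-1},$$
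with values in $M((\lambda))$. It sends $c^b$ to the complete symmetric polynomial $h_{b-a}(\xi_0,\dots,\xi_a)$, which is $1$ for $b=a$ and $0$ for $b<a$.

Apply to $g$ the divided difference of order $\alpha_i$ in each variable $c_i$, and call the result $\Delta$. The denominators have order at most $|\alpha|/(q-1)$ in case a), and at most $|\alpha|+|\alpha|/(q-1)$ in case b). In both cases this is less than $e$, so $\Delta\in\lambda M[[\lambda]]$. On the other hand,
$$\Delta=\sum_{\beta\geqslant\alpha}g_\beta\prod_i h_{\beta_i-\alpha_i}(\xi_0,\dots,\xi_{\alpha_i}),$$
where $\beta\geqslant\alpha$ is understood componentwise. In case a) only the term $\beta=\alpha$ occurs. In case b) all the other terms are divisible by $\lambda$, because the nodes are.
\end{proof}

\subsection{Linear combinations of two elements}

\begin{lemma}\label{l:two}
Let a ring $A$ satisfy $x^n=0$, and let $z_1,z_2\in A$. Then $Z_\alpha(z_1,z_2)=0$ whenever $|\alpha|\geqslant 3n-2$.
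\end{lemma}

\begin{proof}
By Levitzki's theorem we may replace $A$ by the nilpotent subring generated by $z_1,z_2$. Use Notation \ref{n:G} with $\Phi=\Z$. We must show that $D\leqslant 3n-3$. We may assume $D\geqslant n$, so that $e\geqslant1$.

Modulo $\lambda$, the polynomial $G$ is the nonzero binary form
$$F(c_1,c_2)=\sum_{i=0}^{D}Z_{(i,D-i)}\,c_1^ic_2^{D-i}.$$
Consider the three polynomials $G(c,1)$, $G(1+c,1)$ and $G(1,c)$ in one variable $c$. By Corollary \ref{c:G}, each of them satisfies the hypothesis of Lemma \ref{l:int} with $q=2$, $s_0=0$, $s_1=1$. By case b) of that lemma, the coefficient of $c^\mu$ in each of $F(c,1)$, $F(1+c,1)$ and $F(1,c)$ vanishes whenever $2\mu<e$.

Put $d=\lceil e/2\rceil$ and $f(c)=F(c,1)\in A[c]$. The three conclusions say that $f$ is divisible by $c^d$, that $f$ is divisible by $(c-1)^d$, and that $\deg f\leqslant D-d$. The polynomials $c^d$ and $(c-1)^d$ generate the unit ideal of $\Z[c]$. So $f$ is divisible by their product, which is monic of degree $2d$. Since $f\ne0$, we get $2d\leqslant D-d$. Therefore
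$$3(D-n+1)=3e\leqslant 6d\leqslant 2D,$$
that is, $D\leqslant 3n-3$.
\end{proof}

\subsection{Completion of the proofs of Theorem \ref{t:scal} and Corollary \ref{c:mat}}

Let $\Phi_0=\Z[\zeta]$, where $\zeta^2-\zeta+1=0$. Since $\zeta(1-\zeta)=1$, the elements $0,1,\zeta$ have invertible pairwise differences. The ring $A'=A\otimes_{\Z}\Phi_0=A\oplus A\zeta$ contains $A$. Every element of $A'$ has the form $z_1+z_2\zeta$ with $z_1,z_2\in A$. By Lemma \ref{l:two} and \eqref{e:pow}, the ring $A'$ satisfies $x^{n'}=0$, where $n'=3n-2$.

Take any $z_1,\dots,z_r\in A$. By Levitzki's theorem they generate a nilpotent $\Phi_0$-subalgebra of $A'$. Use Notation \ref{n:G} for this subalgebra, with $n'$ in place of $n$. Choose $\alpha$ such that $|\alpha|=D$ and $Z_\alpha\neq0$. The polynomial $G$ has total degree $D$ in $c$. Its coefficient at $c^\alpha$ is $Z_\alpha$, which is not divisible by $\lambda$. So Corollary \ref{c:G} and case a) of Lemma \ref{l:int} with $q=3$ give
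$$D/2\geqslant e=D-n'+1 .$$
Hence $D\leqslant 2n'-2=6n-6$. We have shown that
\begin{equation}\label{e:strict}
Z_\alpha(z_1,\dots,z_r)=0\quad\text{for all } z_1,\dots,z_r\in A \text{ and } |\alpha|\geqslant 6n-5 .
\end{equation}
Every element of $A\otimes_{\Z}\Phi$ has the form $\sum_i z_i\otimes c_i$. So \eqref{e:pow} and \eqref{e:strict} give {\bf Theorem \ref{t:scal}}.

\medskip
Now put $m=6n-5$ and let $X\in M_k(A)$. The entries of $X$ generate a nilpotent ring. So for $T=\operatorname{diag}(t_1,\dots,t_k)$, where the $t_i$ are commuting variables, the matrix $H=(1-TX)^{-1}=\sum_j(TX)^j$ is a polynomial in the $t_i$.

Let $H'$ be the value of $H$ at $t_1=0$. Then
$$H=H'\sum_{j\geqslant0}t_1^{\,j}(E_{11}XH')^j,\qquad (E_{11}XH')^j=z^{j-1}E_{11}XH'\quad(j\geqslant1),$$
where $z=(XH')_{11}\in A[t_2,\dots,t_k]$. By Theorem \ref{t:scal} we have $z^m=0$. So $H$ has degree at most $m$ in $t_1$, and likewise in each $t_i$. Its homogeneous component $(TX)^{km+1}$ is therefore zero. Putting all $t_i=1$ gives $X^{km+1}=0$. Since $km+1\leqslant 6kn$, this proves {\bf Corollary \ref{c:mat}}.

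\section{An estimate for the degrees of matrix invariants}

\subsection{The outline of the proof of Theorem \ref{t:inv}}

In this section $K$ is algebraically closed of characteristic $p>0$, and $l\geqslant2$. Let $C=K[M_n^l]^{GL_n}$, and let $\m$ be the ideal of invariants without constant term. The algebra $C$ is finitely generated and has Krull dimension $\delta=(l-1)n^2+1$ \cite{Pro}.

Derksen's method \cite{Der} bounds the degrees of generators in terms of the degree of equations for the null cone; it is also used in \cite{DM}. We show that equations of degree $O(n)$ suffice. We then pass to generators by the Brian\c con--Skoda theorem, which does not require the equations to have equal degrees.

Two known results are used.

\medskip
{\bf Linear bound for the length} (Vorotnikov, Glebskii, Shipova, Afanasev \cite[Theorem 1.1]{VGSA}). {\it If a set of matrices generates $M_k(K)$ as a unital algebra, then the words of length at most $(3/\sqrt2)k-2$ in these matrices, including the empty word, span $M_k(K)$.}

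\medskip
{\bf Brian\c con--Skoda theorem for $C$.} {\it If $I\subset C$ is an $\m$-primary ideal, then every element of $C$ integral over $I^\delta$ belongs to $I$.}

\medskip
The second statement is obtained from the literature as follows. The module $K[M_n^l]$ has a good filtration \cite{Don}. So $C$ is strongly $F$-regular by Hashimoto's theorem \cite{Has}, and all ideals of the local ring $C_\m$ are tightly closed. Since $K$ is infinite, $IC_\m$ has a reduction $J$ generated by $\delta$ elements. By Hochster and Huneke \cite[Theorem 5.4]{HH}, the integral closure of $J^\delta$ lies in the tight closure of $J$, which is $J$. Finally, $J^\delta$ and $I^\delta C_\m$ have the same integral closure, and $IC_\m\cap C=I$.

\subsection{Equations of the null cone}

\begin{lemma}\label{l:null}
Put $\rho=\lfloor 3n/\sqrt2\rfloor$. If all homogeneous invariants of degrees $1,\dots,\rho$ vanish at $S\in M_n^l$, then all elements of $\m$ vanish at $S$.
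\end{lemma}

\begin{proof}
Invariants take the same values at $S$ and at its semisimplification. So we may assume that $S$ is semisimple, and we must show that $S=0$.

Suppose not. Let $W_1,\dots,W_s$ be the pairwise non-isomorphic simple summands of $K^n$ on which $S$ acts nontrivially. Let $n_i$ be their dimensions and $k_i$ their multiplicities. Let $Q$ be the largest power of $p$ dividing all the $k_i$. Then $\sum n_i\leqslant n/Q$. By the density theorem, the nonempty words in $S$ span $B=\bigoplus_i\End W_i$.

We bound the length of the words needed, by a standard device for direct sums (cf.\ \cite{Mar}). Put $\ell_i=\lfloor 3n_i/\sqrt2\rfloor-2\geqslant0$ and $L=\sum(\ell_i+1)$. Write a word of length $L+1$ as $au_1\cdots u_s$, where $a$ is a letter and $|u_i|=\ell_i+1$. By the linear bound for the length, there is a polynomial $f_i$ of degree at most $\ell_i$ such that $u_i-f_i$ acts as zero on $W_i$. Then $a(u_1-f_1)\cdots(u_s-f_s)=0$ in $B$. So our word is a linear combination of shorter nonempty words. Hence $B$ is spanned by nonempty words of length at most $L\leqslant 3n/(\sqrt2\,Q)$.

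The functional $\tau=\sum_i(k_i/Q)\tr_{W_i}$ on $B$ is nonzero, since some $k_i/Q$ is prime to $p$. Choose a nonempty word $w$ of length at most $L$ with $\tau(w)\ne0$. Then
$$\det(1+t\,w(S))=\Bigl(\prod_i\det(1+t\,w|_{W_i})^{k_i/Q}\Bigr)^{Q}=1+\tau(w)^Q\,t^Q+\cdots .$$
The coefficient of $t^Q$ in $\det(1+t\,w)$ is a homogeneous invariant of degree $Q|w|\leqslant\rho$. It does not vanish at $S$, which is a contradiction.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:inv}}

Let $C_0$ be the subalgebra, and $I$ the ideal, of $C$ generated by the homogeneous invariants of degrees $1,\dots,\rho$. The quotient map $M_n^l\to\operatorname{Spec}C$ is surjective, so Lemma \ref{l:null} shows that $I$ is $\m$-primary. By the graded Nakayama lemma, $C$ is a finite $C_0$-module.

Let $u\in C$ be homogeneous of degree $b\geqslant\rho\delta$. It satisfies an equation
$$u^s+a_1u^{s-1}+\dots+a_s=0,$$
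in which $a_j\in C_0$ is homogeneous of degree $jb$. A monomial of degree $jb$ in the generators of $C_0$ has at least $jb/\rho\geqslant j\delta$ factors. Hence $a_j\in I^{j\delta}$, that is, $u$ is integral over $I^\delta$. By the Brian\c con--Skoda theorem, $u\in I$. Since $b>\rho$ and $I$ is generated in degrees at most $\rho$, it follows that $u\in\m^2$.

Thus $C$ is generated in degrees less than $\rho\delta$, and {\bf Theorem \ref{t:inv}} is proved.

\section{An estimate from below}

\subsection{The algebra}

Let $K$ have characteristic $p\leqslant n$. Put
$$h=\left\lfloor\frac{n+p}{2p}\right\rfloor\geqslant1,\qquad k=2h-1 ,$$
so that $pk\leqslant n$. Let $R$ be the commutative $K$-algebra with generators $y_{a,u,v}$, where $1\leqslant a\leqslant l-1$ and $1\leqslant u,v\leqslant h$, and with relations $y_{a,u,v}^{\,p}=0$. The $p$th power of every element in the maximal ideal of $R$ is zero.

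Let matrices act on the right on the basis $e_1,\dots,e_k$ of $R^k$. Define $J,X_1,\dots,X_{l-1}\in M_k(R)$ by
$$e_iJ=e_{i+1}\quad(i<k),\qquad e_kJ=0,$$
$$e_{2h-u}X_a=\sum_{v=1}^h y_{a,u,v}\,e_v\quad(1\leqslant u\leqslant h),\qquad e_iX_a=0\quad(i<h).$$
Let $B$ be the $K$-algebra without unit generated by these $l$ matrices.

\begin{lemma}\label{l:B}
The algebra $B$ satisfies $x^n=0$.
\end{lemma}

\begin{proof}
Modulo the maximal ideal of $R$, every $z\in B$ is strictly triangular. So all coefficients of its characteristic polynomial $\chi(t)$, except the leading one, lie in that ideal. Hence $\chi(t)^p=t^{pk}$, and $z^{pk}=0$ by the Cayley--Hamilton theorem.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{t:low}}

Consider the directed multigraph on the vertices $1,\dots,h$ which has, for every triple $(a,u,v)$, exactly $p-1$ edges from $u$ to $v$ with label $a$. It has $T=(l-1)(p-1)h^2$ edges. It is connected, and each vertex has in-degree and out-degree $T/h$. Choose an Eulerian circuit $v_0,v_1,\dots,v_T=v_0$, and let $a_t$ be the label of its $t$th edge. Put
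$$W=\prod_{t=1}^{T}J^{\,2(h-v_{t-1})}X_{a_t},$$
with the factors written from left to right. The mean value of $v_{t-1}$ is $(h+1)/2$. So $W$ has length $Th=(l-1)(p-1)h^3$.

\begin{lemma}\label{l:W}
The monomial $Y=\prod_{a,u,v}y_{a,u,v}^{\,p-1}$ occurs in $\tr W$ with coefficient $1$.
\end{lemma}

\begin{proof}
By the definition of the matrices, $\tr W$ is the sum of the monomials $\prod_t y_{a_t,u'_t,v'_t}$ over all sequences $u'_1,\dots,u'_T$ and $v'_0,\dots,v'_T=v'_0$ in $\{1,\dots,h\}$ such that
\begin{equation}\label{e:path}
u'_t+v'_{t-1}=2v_{t-1}\qquad(1\leqslant t\leqslant T).
\end{equation}
The choice $u'_t=v_{t-1}$, $v'_t=v_t$ gives $Y$.

Suppose that some choice gives $Y$. Then each of the three sequences $(u'_t)$, $(v'_{t-1})$, $(v_{t-1})$, $1\leqslant t\leqslant T$, takes every value exactly $T/h$ times. So they have the same sum of squares. By \eqref{e:path},
$$\sum_t(u'_t-v'_{t-1})^2=2\sum_t (u'_t)^2+2\sum_t (v'_{t-1})^2-4\sum_t v_{t-1}^2=0 .$$
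Hence $u'_t=v'_{t-1}=v_{t-1}$ for all $t$, and the choice is unique.
\end{proof}

Since $Y\ne0$ in $R$, the word $W$ is nonzero in $B$. Together with Lemma \ref{l:B} this gives {\bf Theorem \ref{t:low}}.

\section{Proof of the main Theorem \ref{t:main}}

\subsection{The estimate from above}

We use the following reduction, which Domokos deduced from a theorem of Zubkov \cite{Zub}.

\medskip
{\bf Theorem} (Domokos \cite{Dom}). {\it For an infinite field $K$ of positive characteristic, $N_K(l,m)\leqslant\beta_K(m,l+1)$.}

\medskip
Put $m=6n-5$. Let $\mathcal A$ be the quotient of the free ring on $x_1,\dots,x_l$ by the ideal generated by all $Z_\alpha(w_1,\dots,w_r)$, where $|\alpha|=m$ and the $w_i$ are nonempty words. These relations are homogeneous. So $\mathcal A$ is graded, and each component $\mathcal A_j$ is a finitely generated abelian group. By \eqref{e:strict}, the ring $F_{l,n}$ is a quotient of $\mathcal A$.

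Let $K$ be algebraically closed of positive characteristic. By \eqref{e:pow}, the $K$-algebra $\mathcal A\otimes_{\Z}K$ satisfies $x^m=0$. By Domokos's theorem and Theorem \ref{t:inv}, we have $\mathcal A_j\otimes_{\Z}K=0$ for all
$$j\geqslant j_0:=\left\lfloor\frac3{\sqrt2}\,m\,(lm^2+1)\right\rfloor .$$
The number $j_0$ does not depend on the characteristic. So $\mathcal A_j=p\mathcal A_j$ for all primes $p$ and all $j\geqslant j_0$. As $\mathcal A_j$ is finitely generated, it is zero. Therefore
$$N(l,n)\leqslant j_0\leqslant\frac3{\sqrt2}\,l\,(m+1)^3<\frac{648}{\sqrt2}\,l\,n^3<460\,l\,n^3 .$$

\subsection{The estimate from below}

Apply Theorem \ref{t:low} with $K=\mathbb F_2$. Since $\lfloor(n+2)/4\rfloor\geqslant(n-1)/4$, we obtain
$$N(l,n)\geqslant N_{\mathbb F_2}(l,n)>\frac{(l-1)(n-1)^3}{64}.$$
This completes the proof of {\bf Theorem \ref{t:main}}.

\section{Comments}

The recent preprint \cite{VGSA} enters only in Lemma \ref{l:null}. If Shitov's earlier bound $2k\log_2k+4k-4$ \cite{Shi} is used there instead, the same proof gives $N(l,n)=O(ln^3\log n)$. Theorems \ref{t:scal} and \ref{t:low} depend on neither result.

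Theorem \ref{t:inv} has the right order. Indeed, Domokos's theorem and Theorem \ref{t:low} give $\beta_K(n,l)>(l-2)(p-1)\lfloor(n+p)/(2p)\rfloor^3$ for $l\geqslant3$ and $p\leqslant n$.

Theorem \ref{t:low} also limits the combinatorial method of \cite{BK}. Recall that a word is \emph{$n$-divisible} if it contains $n$ consecutive subwords in lexicographically decreasing order. In the algebra $B$ with $p=2$, take the lexicographically least nonzero word of length $|W|$. It contains no $n$th power. It is not $n$-divisible either, since the complete linearization of $x^n=0$ would express it through smaller words. So a word over $l$ letters can have length at least $(l-1)(n-1)^3/64$ and avoid both properties.

Two questions are not settled here. The first is the dependence of $N_K(l,n)$ on a growing characteristic $p\leqslant n$, where our two estimates differ by a factor of order $p^2$. The second is Kuzmin's conjecture that the nilpotency degree in characteristic zero is exactly $n(n+1)/2$.

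\end{document}
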